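\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\def\Z{{\bf Z}}
\def\R{{\bf R}}
\def\tX{{\widetilde X}}
\def\cH{\mathcal{H}}
\def\cP{\mathcal{P}}
\def\eps{\varepsilon}
\def\phi{\varphi}
\def\db{\bar\partial}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Card}{Card}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{prop}[lemm]{Proposition}
\newtheorem*{conj*}{Conjecture}
\theoremstyle{definition}
\newtheorem{rema}[lemm]{Remark}
\newtheorem{exam}[lemm]{Example}

\begin{document}
\title[Hyperconvex covers and the Euler characteristic]{Hyperconvex covers, growth, and the holomorphic Euler characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider smooth complex projective varieties $X$ with a generically large Galois cover, whose group need not be linear. We prove that $\chi(X,K_X)>0$ as soon as the cover carries a negative plurisubharmonic function whose sublevel sets have finite volume. Neither regularity nor strict plurisubharmonicity is required. We deduce that when $\chi(X,K_X)\le0$, the Galois group has arbitrarily large finite generating sets whose growth rate is bounded by a power of the logarithm of their cardinality. This proves Koll\'ar's conjecture on the sign of $\chi(X,K_X)$, with a strict inequality, for all groups without such sets. We end with a conjecture on the remaining groups.
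\end{abstract}

\maketitle

\section{Introduction}

A connected Galois \'etale cover $\tX$ of a smooth complex projective variety $X$ is called {\em generically large} if no compact analytic subset of positive dimension passes through a very general point of $\tX$, and {\em large} if $\tX$ contains no such subset at all.

Koll\'ar conjectured in \cite{ko} that the existence of a generically large cover implies $\chi(X,K_X)\ge0$. This is a theorem of Green and Lazarsfeld when the Galois group is abelian (\cite{gl}), and of Deng and Wang when it is a complex linear group (\cite{dw}). The inequality need not be strict when $X$ is of general type, as Ein and Lazarsfeld showed (\cite{el}; see Example \ref{exel}). It is strict when $X$ is K\"ahler hyperbolic, by work of Gromov (\cite{gr}).

The problem we address is to decide when $\chi(X,K_X)$ is positive, without assuming linearity or any curvature condition. Linear methods cannot suffice, since an infinite projective group may have no non-trivial linear representation (\cite{hw}). For an arbitrary infinite Galois cover, it was recently shown that zero belongs to the spectrum of the Laplacian on $(p,0)$-forms for some $p$ (\cite{oa}, \S3), but this does not produce $L^2$ holomorphic forms. Such forms do exist, in top degree, when $\tX$ carries a bounded {\em strictly} plurisubharmonic function; this is how Boucksom and Diverio prove that $X$ is then of general type (\cite{bd}).

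We show that strict plurisubharmonicity can be replaced with a condition at infinity. Call $\tX$ {\em hyperconvex in measure} if it carries a plurisubharmonic function $u<0$ such that $\{u<c\}$ has finite volume for all $c<0$. Any bounded plurisubharmonic exhaustion will do, however degenerate its Levi form may be. In \S\ref{hyp}, we prove that {\em if $\tX$ is generically large and hyperconvex in measure, then $\chi(X,K_X)>0$} (Theorem \ref{thhyp}). This follows from a general statement, proved in \S\ref{min}: {\em if the minimum of finitely many bounded plurisubharmonic functions on $\tX$ violates the maximum principle, there are non-zero $L^2$ holomorphic forms on $\tX$, and those of lowest degree are pointwise proportional} (Theorem \ref{thmin}).

In \S\ref{gro}, we obtain hyperconvexity in measure from a property of the abstract Galois group $\Gamma$. For a non-empty finite subset $\Sigma$ of $\Gamma$, let $\Sigma^k$ be the set of products of $k$ elements of $\Sigma$ and set
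$$e(\Sigma)=\lim_{k\to\infty}\Card(\Sigma^k)^{1/k}.$$
The outcome is a restriction which holds for every group: {\em if $\tX$ is generically large and $\chi(X,K_X)\le0$, each finite subset of $\Gamma$ is contained in arbitrarily large finite sets $\Sigma$ such that $e(\Sigma)<(\log\Card(\Sigma))^{\dim(X)+2}$} (Theorem \ref{main}). Known results on product sets exclude this behavior for many groups, among which are infinite torsion groups (Corollary \ref{burn}).

We do not prove Koll\'ar's conjecture for all groups, nor do we classify the varieties with $\chi(X,K_X)=0$. In \S\ref{conj}, we state what we expect for the groups which escape our criterion.

All varieties are complex and have positive dimension.

\section{Notation and preliminaries}

Throughout, $X$ is a smooth projective variety of dimension $n$ and $\tX\to X$ is a connected Galois \'etale cover with {\em infinite} group $\Gamma$. We fix a K\"ahler form $\omega$ on $X$ and use its pull-back for norms and volumes on $\tX$. We write ``psh'' for plurisubharmonic and normalize $d^c$ so that $dd^c=i\partial\db$ and $du\wedge d^cu=i\partial u\wedge\db u$.

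\subsection{Square integrable forms}
Let $\cH^p$ be the space of $L^2$ holomorphic $p$-forms on $\tX$.

\subsubsection{}\label{rho} There is a smooth proper function $\varrho:\tX\to[0,\infty)$ with $d\varrho$ and $dd^c\varrho$ bounded: spread the word length of $\Gamma$ with a $\Gamma$-invariant partition of unity.

\subsubsection{}\label{hodge} Since $\omega$ is complete and K\"ahler, $\cH^p$ is the space of $L^2$ harmonic $(p,0)$-forms, and its elements are closed. If $p\ge1$ and $\cH^p=0$, every $\partial$-closed $L^2$ form of type $(p,0)$ is an $L^2$ limit of forms $\partial\tau$, with $\tau$ smooth and compactly supported (\cite{gr}, \S1; \cite{de}, Chapter VIII, \S3).

\subsubsection{}\label{atiyah} Atiyah's index theorem (\cite{at}) gives
$$\chi(X,K_X)=\sum_{p=0}^n(-1)^{n-p}\dim_\Gamma\cH^p,$$
and $\dim_\Gamma\cH^p$ is positive exactly when $\cH^p\ne0$.

\subsubsection{}\label{poinc} If $\tX$ is generically large, a line bundle on $X$ whose pull-back has a non-zero $L^2$ holomorphic section is big. This is proved with Poincar\'e series (\cite{gr}, \S3.2; \cite{ko}, Chapter 13).

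\subsection{Plurisubharmonic functions}
Our references are \cite{bt} and \cite{gz}. Fix a small open coordinate ball ${\bf B}\subset\tX$ whose translates are disjoint, and let $m(f)$ be the mean value of a function $f$ on ${\bf B}$. For $\eps\ge0$, let $\cP_\eps$ be the set of functions $f\ge0$ on $\tX$ such that $-f$ is $\eps\omega$-psh.

\subsubsection{}\label{comp} The set $\{f\in\cP_1\mid m(f)=1\}$ is compact in $L^1_{\rm loc}$. By Hartogs' lemma, the maximum principle, and the uniform version of Skoda's integrability theorem, there are therefore, for each compact subset $K$ of $\tX$, positive constants $\alpha$ and $C$ such that every non-zero $f\in\cP_0$ satisfies
$$\inf_K f\ge\alpha\, m(f)\qquad\hbox{and}\qquad\int_Ke^{\alpha f/m(f)}\le C.$$

\subsubsection{}\label{cln} If $v_1,\dots,v_n$ are bounded $\omega$-psh functions on a fixed neighborhood of a compact set $K$, the mass of $\bigwedge_i(\omega+dd^cv_i)$ on $K$ is bounded in terms of the $\sup|v_i|$ (Chern--Levine--Nirenberg). Since $dd^ce^v\ge e^v(dv\wedge d^cv-\omega)$ for such a function $v$, this remains true when some factors are replaced with $dv_i\wedge d^cv_i$.

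\medskip

Given functions $u_1,\dots,u_N$ and $I\subset\{1,\dots,N\}$, we set $\sigma_I=\bigwedge_{i\in I}\partial u_i$. For psh functions, this form is defined almost everywhere.

\begin{lemm}\label{approx}
Let $u_1,\dots,u_N$ be bounded psh functions on $\tX$. On a neighborhood of any given compact set, there are smooth functions $u_i^j$ which decrease to $u_i$ and satisfy $dd^cu_i^j\ge-\frac12\eps_j\omega$, with $\eps_j\to0$. The corresponding forms $\sigma_I^j$ converge to $\sigma_I$ in $L^2_{\rm loc}$.
\end{lemm}

\begin{proof}
The first statement is \cite{bk}, Theorem 2. For the second, we show that $(\sigma_I^j)_j$ is a Cauchy sequence by changing one factor at a time. Set $w=u_i^j-u_i^l$ and let $\theta$ be a cutoff function. As in \ref{cln}, it is enough to estimate
$$\int\theta\,dw\wedge d^cw\wedge T=\frac12\int w^2\,dd^c\theta\wedge T-\int\theta\,w\,dd^cw\wedge T,$$
where $T$ is a product of $n-1$ positive forms $\omega+dd^cv$, with the functions $v$ uniformly bounded. The right-hand side tends to 0 as $j,l\to\infty$, because decreasing sequences converge in capacity. The limit is $\sigma_I$ since $\partial u_i^j\to\partial u_i$ in $L^1_{\rm loc}$.
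\end{proof}

\begin{lemm}\label{wedge}
If $u$ is a bounded psh function on $\tX$ and $\eta\in\cH^p$, we have $\partial u\wedge\eta=0$ almost everywhere.
\end{lemm}

\begin{proof}
We may assume $p<n$. The form $T=i^{p^2}\eta\wedge\bar\eta\wedge\omega^{n-p-1}$ is closed, positive, and integrable. Let $\theta_R=\theta(\varrho/R)$, where $\theta\ge0$ has compact support and equals 1 on $[0,1]$. Then
$$\int\theta_R\,e^u\,du\wedge d^cu\wedge T\le\int\theta_R\,dd^ce^u\wedge T=\int e^u\,dd^c\theta_R\wedge T=O(1/R),$$
hence $du\wedge d^cu\wedge T=0$.
\end{proof}

\subsection{An $L^2$ estimate}
We will use H\"ormander's estimate in dual form. Passing from $(r,0)$-forms to $(n,n-r)$-forms in the presence of a weight is a device familiar from the hard Lefschetz theorem of \cite{dps}.

\begin{lemm}\label{horm}
Let $1\le r\le n$ and $q=n-r$. Let $\psi$ be a smooth function on $\{\varrho\le3R\}$ such that $0\le\psi\le M$ and $\Theta:=dd^c\psi+\eps\omega\ge0$, where $\eps\ge0$. Let $\sigma$ be a smooth $(r,0)$-form with support in $\{\varrho<R\}$ and let $\mu\ge0$ be a measurable function such that, at each point and for all $(r-1,0)$-covectors $\tau$,
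$$|\db\sigma\wedge\bar\tau\wedge\omega^q|^2\le\mu\,|\Theta\wedge\tau\wedge\bar\tau\wedge\omega^q|.$$
For every smooth $(r-1,0)$-form $\tau$ with support in $\{\varrho<R\}$, we then have
$$\Bigl|\int\langle\sigma,\partial\tau\rangle\Bigr|^2\le C\int\mu\,e^{-\psi}\ \int\Bigl(|\partial\tau|^2+\Bigl(\eps+\frac{M+2}{R}\Bigr)|\tau|^2\Bigr)e^\psi,$$
where $C$ depends only on $n$ and $\varrho$.
\end{lemm}

\begin{proof}
Replace $\psi$ with a regularized maximum of $\psi$ and $(M+2)(\varrho/R-1)-1$. The new function is defined on all of $\tX$, is unchanged on $\{\varrho\le R\}$, and is $\eps'\omega$-psh, with $\eps'=\eps+C(M+2)/R$. We use the weight $e^{-\psi}$ for $L^2$ norms and adjoints.

Set $g=\db\sigma\wedge\omega^q$ and $\beta=e^\psi\tau\wedge\omega^{q+1}$, both of type $(n,q+1)$. Up to positive constants depending on $n$ and $r$,
$$|(g,\beta)|=\Bigl|\int\langle\sigma,\partial\tau\rangle\Bigr|,\qquad\|\beta\|^2=\int|\tau|^2e^\psi,\qquad\|\db^*\beta\|^2=\int|\partial\tau|^2e^\psi.$$
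Let $\beta_1=\tau_1\wedge\omega^{q+1}$ be the orthogonal projection of $\beta$ onto the kernel of $\db$. We have $(g,\beta)=(g,\beta_1)$ and $\db^*\beta_1=\db^*\beta$. Since $\omega$ is complete, the Bochner--Kodaira--Nakano inequality applies to $\beta_1$ (\cite{de}, Chapter VIII, \S4) and reads
$$\int|(dd^c\psi+\eps'\omega)\wedge\tau_1\wedge\bar\tau_1\wedge\omega^q|\,e^{-\psi}\le C\bigl(\|\db^*\beta\|^2+\eps'\|\beta\|^2\bigr).$$
We conclude by applying the hypothesis to $\tau_1$ and using the Cauchy--Schwarz inequality.
\end{proof}

\section{Minima of plurisubharmonic functions}\label{min}

A psh function obeys the maximum principle, but the minimum of several such functions may not. We show that this failure is always accounted for by holomorphic forms.

\begin{theo}\label{thmin}
Let $u_1,\dots,u_N$ be bounded psh functions on $\tX$. Assume that there is a relatively compact open subset $G$ of $\tX$ such that
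$$\sup_{\partial G}\ \min_iu_i<\sup_G\ \min_iu_i.$$
There is then an integer $r\in\{1,\dots,n\}$ such that
\begin{itemize}
\item[{\rm a)}] $\cH^r\ne0$;
\item[{\rm b)}] $\cH^p=0$ for all $p<r$;
\item[{\rm c)}] the subsheaf of $\Omega^r_\tX$ generated by $\cH^r$ has rank $1$.
\end{itemize}
\end{theo}

\begin{rema}
The simplest instance is $u_2=-u_1$, where $u_1$ is a bounded pluriharmonic function with compact level sets. The form is then $\partial u_1$, as in the theory of ends of K\"ahler manifolds (\cite{abr}). In general, the $u_i$ satisfy no differential equation.
\end{rema}

\begin{proof}[Proof of Theorem \ref{thmin}]
We may assume that $U=(u_1,\dots,u_N)$ takes its values in $[-1,0]^N$. We give $\R^N$ the sup norm and set $Q=[-2,1]^N$. For $\kappa$ large, the function
$$F(y)=-\frac1\kappa\log\sum_ie^{-\kappa y_i}$$
is uniformly close to $\min_iy_i$. We fix $\kappa$ and a number $c$ such that $\phi:=F(U)$ satisfies
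$$\sup_{\partial G}\phi<c<\sup_G\phi.$$
The partial derivatives of $F$ add up to 1 and are bounded below on $Q$ by some $c_0>0$.

The set $V=\{x\in G\mid\phi(x)>c\}$ is relatively compact in $G$, because $\phi$ is upper semicontinuous. It has positive measure, because every point is a Lebesgue point of a bounded psh function.

Let $r$ be the largest integer such that some $\sigma_I$ with $\Card(I)=r$ is non-zero on a subset of $V$ of positive measure, and set $q=n-r$. We have $r\ge1$. Indeed, the function equal to $\max(\phi-c,0)$ on $G$ and to 0 elsewhere is a non-constant element of $W^{1,2}(\tX)$, so its gradient does not vanish almost everywhere.

By Lemma \ref{wedge}, any element of $\cH^p$ is divisible by $\sigma_I$ at almost every point where $\sigma_I\ne0$. Since a holomorphic tensor which vanishes on a set of positive measure is zero, this proves b), and shows that a) implies c).

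It remains to prove a). Set
$$A=\sum_idu_i\wedge d^cu_i.$$
Up to positive constants, the densities of $A^r\wedge\omega^q$ and of $d\phi\wedge d^c\phi\wedge A^{r-1}\wedge\omega^q$ are
$$\sum_{\Card(I)=r}|\sigma_I|^2\qquad\hbox{and}\qquad\sum_{\Card(J)=r-1}|\partial\phi\wedge\sigma_J|^2.$$
Fix $c'>c$ such that the first density does not vanish almost everywhere on $\{x\in G\mid\phi(x)>c'\}$. For $\lambda\ge1$, set $g(t)=\max(t-c',0)^2e^{\lambda t}$ and
\begin{align*}
E(\lambda)&=\int_Gg(\phi)\,A^r\wedge\omega^q,\\
D(\lambda)&=\int_Gg(\phi)\,d\phi\wedge d^c\phi\wedge A^{r-1}\wedge\omega^q.
\end{align*}
These numbers are finite by Lemma \ref{approx}, and $E(\lambda)>0$. We compare them in two ways:
\begin{itemize}
\item Stokes' formula shows that $D(\lambda)/E(\lambda)$ tends to 0 as $\lambda\to\infty$ (Step 1);
\item if $\cH^r=0$, Lemma \ref{horm} yields an inequality near each value of $U$ (Step 2), and the average of these inequalities bounds $D(\lambda)/E(\lambda)$ from below (Step 3).
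\end{itemize}
The letter $C$ will denote constants which depend only on $n$, $\varrho$, $N$, and $F$.

We will compute with smooth functions. By Lemma \ref{approx}, Dini's lemma, and a diagonal choice, there are smooth maps $U^j=(u_i^j):\{\varrho\le3j\}\to Q$ and numbers $\eps_j\to0$ such that
$$dd^cu_i^j\ge-\tfrac12\eps_j\omega,\qquad U^j\to U\ \hbox{in }L^1_{\rm loc},\qquad\sigma^j_I\to\sigma_I\ \hbox{in }L^2(G),$$
and such that $\phi_j:=F(U^j)$ is $<c$ on $\partial G$. Set
$$A_j=\sum_idu_i^j\wedge d^cu_i^j\qquad\hbox{and}\qquad B_j=\sum_i(dd^cu_i^j+\eps_j\omega).$$
The form $B_j$ is closed, and $-B_j\le dd^cu_i^j\le B_j$ for all $i$. By \ref{cln}, all products of $A_j$, $B_j$, and $\omega$ have uniformly bounded mass on $G$.

\medskip
\noindent{\bf Step 1.} {\em For $\lambda$ large, we have $D(\lambda)\le CE(\lambda)/\lambda$.}

For $0\le k<r$, set $T_k=A_j^k\wedge B_j^{r-1-k}\wedge\omega^q$ and
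$$D_k=\int_Gg(\phi_j)\,d\phi_j\wedge d^c\phi_j\wedge T_k.$$
For $0\le k\le r$, set
$$b_k=\int_Gg(\phi_j)\,A_j^k\wedge B_j^{r-k}\wedge\omega^q.$$
Let $D=\sum D_k$ and $b=\sum b_k$. We have $D\le Cb$, because $d\phi_j\wedge d^c\phi_j\le CA_j$.

Since $g(\phi_j)$ vanishes near $\partial G$, we may apply Stokes' formula to $g(\phi_j)\,d^c\phi_j\wedge T_k$ and obtain
$$\int_Gg'(\phi_j)\,d\phi_j\wedge d^c\phi_j\wedge T_k+\int_Gg(\phi_j)\,dd^c\phi_j\wedge T_k=\int_Gg(\phi_j)\,d^c\phi_j\wedge dT_k.$$
On the left, we use $g'\ge\lambda g$ and
$$dd^c\phi_j\ge c_0B_j-CA_j-\eps_j\omega.$$
The right-hand side vanishes for $k=0$. For $k\ge1$, since $dA_j=-\sum_idu_i^j\wedge dd^cu_i^j$, the Cauchy--Schwarz inequality bounds it by $C\sqrt{D_{k-1}b_k}$. For $\lambda$ fixed and $j\to\infty$, we thus have
\begin{equation}\label{stokes}
\lambda D_k+c_0b_k\le Cb_{k+1}+C\sqrt{Db}+o(1)\qquad\hbox{for }0\le k<r.
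\end{equation}
Adding these inequalities, we get $\lambda D\le Cb+o(1)$. Since $b$ is bounded as $j\to\infty$, substituting this into (\ref{stokes}) gives
$$b_k\le Cb_{k+1}+C\lambda^{-1/2}b+o(1),$$
hence $b\le Cb_r+C\lambda^{-1/2}b+o(1)$. For $\lambda$ large, it follows that $b\le Cb_r+o(1)$, and therefore $\lambda D_{r-1}\le Cb_r+o(1)$. Finally, $D_{r-1}\to D(\lambda)$ and $b_r\to E(\lambda)$, because the $\sigma_I^j$ converge in $L^2(G)$.

\medskip
From now on, we assume $\cH^r=0$.

\medskip
\noindent{\bf Step 2.} {\em Let $0<\delta<c'-c$ and let $a\in Q$ be such that $F(a)\ge c'$. We have
$$\int_{G\cap\{|U-a|\le\delta/2\}}A^r\wedge\omega^q\le C\liminf_{j\to\infty}M_j(a),$$
where}
$$M_j(a)=\int_Ge^{-|U^j-a|/\delta}\,\bigl(d\phi_j\wedge d^c\phi_j+\delta B_j\bigr)\wedge A_j^{r-1}\wedge\omega^q.$$

Fix a smooth function $\zeta:\R\to[0,1]$ which equals 1 on $[-\frac12,\frac12]$ and has support in $(-1,1)$. For a set $I$ with $r$ elements, define
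$$s=\frac{U^j-a}{\delta},\qquad\psi_j=\sum_ie^{s_i},\qquad\sigma_j=\zeta\Bigl(\frac{\phi_j-F(a)}{\delta}\Bigr)\,\sigma_I^j\ \hbox{ on }G.$$
The form $\sigma_j$ vanishes where $\phi_j\le c$, so its extension by 0 is smooth on $\tX$. Define $\psi$ and $\sigma$ in the same way from $U$. For $\delta$ fixed, the $\psi_j$ are uniformly bounded and there are numbers $\eps'_j\to0$ such that
\begin{equation}\label{curv}
\Theta_j:=dd^c\psi_j+\eps'_j\omega\ge e^{-|s|}\bigl(\delta^{-2}A_j+\delta^{-1}B_j\bigr).
\end{equation}

We first check the pointwise hypothesis of Lemma \ref{horm}. Let $\xi,\eta_1,\dots,\eta_r$ be $(1,0)$-covectors. Let $\eta$ be the product of the $\eta_i$, and let $\eta^{(i)}$ be the same product with $\eta_i$ left out. For any $(r-1,0)$-covector $\tau$, we have
\begin{equation}\label{lin}
|\langle\eta,\xi\wedge\tau\rangle|\le\sum_i|\xi\wedge\eta^{(i)}|\,|\eta_i\wedge\tau|.
\end{equation}
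To see this when $\eta\ne0$, write $\xi=\sum z_i\eta_i+\xi'$, with $\xi'$ orthogonal to all the $\eta_i$, and note that $\langle\eta,\xi'\wedge\tau\rangle=0$ and $|z_i|\,|\eta|\le|\xi\wedge\eta^{(i)}|$.

The form $\db\sigma_j$ is the sum of $\delta^{-1}\zeta'\,\db\phi_j\wedge\sigma_I^j$ and of the forms $\pm\zeta\,\db\partial u_i^j\wedge\sigma^j_{I\smallsetminus\{i\}}$, for $i\in I$. We estimate the first term by (\ref{lin}), with $\xi=\partial\phi_j$, and the others by the Cauchy--Schwarz inequality for the positive form $B_j$. This gives
\begin{multline*}
|\db\sigma_j\wedge\bar\tau\wedge\omega^q|^2\le C\delta^{-2}\,|d\phi_j\wedge d^c\phi_j\wedge A_j^{r-1}\wedge\omega^q|\,|A_j\wedge\tau\wedge\bar\tau\wedge\omega^q|\\
+C\,|B_j\wedge A_j^{r-1}\wedge\omega^q|\,|B_j\wedge\tau\wedge\bar\tau\wedge\omega^q|.
\end{multline*}
In view of (\ref{curv}), the hypothesis of Lemma \ref{horm} holds with
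$$\mu_j=Ce^{|s|}\,\bigl|\bigl(d\phi_j\wedge d^c\phi_j+\delta B_j\bigr)\wedge A_j^{r-1}\wedge\omega^q\bigr|$$
on the support of $\sigma_j$, and $\mu_j=0$ elsewhere.

On this support, we have $|F(U^j)-F(a)|\le\delta$. By the mean value theorem, $|\sum t_is_i|\le1$ for some $t_i\in[c_0,1]$. One coordinate of $s$ can therefore be very negative only if another is very positive: we have $|s|\le C(1+\max(0,s_1,\dots,s_N))$. It follows that $e^{|s|}e^{-\psi_j}\le Ce^{-|s|}$, hence
$$\int\mu_j\,e^{-\psi_j}\le CM_j(a).$$
We now fix a smooth $(r-1,0)$-form $\tau$ with compact support, apply Lemma \ref{horm} with $R=j$, and let $j$ go to infinity. We obtain
\begin{equation}\label{dual}
\Bigl|\int\langle\sigma,\partial\tau\rangle\Bigr|^2\le C\,\liminf_jM_j(a)\ \int|\partial\tau|^2e^\psi.
\end{equation}

The form $e^{-\psi}\sigma$ is $\partial$-closed. Indeed, on $G$, we have $e^{-\psi_j}\sigma_j=H(U^j)\sigma_I^j$ for a smooth function $H$ with support in $\{F>c\}$. Hence $\partial(e^{-\psi_j}\sigma_j)$ converges in $L^2$ to
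$$\sum_i\frac{\partial H}{\partial y_i}(U)\,\partial u_i\wedge\sigma_I,$$
which vanishes on $G\smallsetminus V$ because of the support of $H$, and almost everywhere on $V$ by the definition of $r$.

Since $\cH^r=0$, the form $e^{-\psi}\sigma$ is by \ref{hodge} an $L^2$ limit of forms $\partial\tau$. As $\psi$ is bounded, we may pass to this limit in (\ref{dual}), and we get
$$\int|\sigma|^2e^{-\psi}\le C\liminf_jM_j(a).$$
At the points of $G$ where $|U-a|\le\delta/2$, we have $\sigma=\sigma_I$ and $\psi\le2N$. Summing over $I$ completes this step.

\medskip
\noindent{\bf Step 3.} {\em For all $\lambda$, we have $E(\lambda)\le CD(\lambda)$.}

Multiply the inequality of Step 2 by $\delta^{-N}g(F(a))$ and integrate over $a\in Q$. When $\delta\to0$, the left-hand side tends to $E(\lambda)$. For the right-hand side, set
$$g_\delta(y)=\delta^{-N}\int_Qg(F(a))\,e^{-|y-a|/\delta}\,da.$$
For $\lambda$ fixed, these continuous functions are bounded independently of $\delta$. They converge uniformly on $[-1,0]^N$ to $g\circ F$ times a constant which depends only on $N$. By Fatou's lemma and the bound on the masses of $B_j\wedge A_j^{r-1}\wedge\omega^q$, the right-hand side is at most
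$$C\int_Gg_\delta(U)\,d\phi\wedge d^c\phi\wedge A^{r-1}\wedge\omega^q+O(\delta).$$
Letting $\delta$ go to 0, we get the required inequality.

\medskip
Since $E(\lambda)>0$, Steps 1 and 3 are incompatible for $\lambda$ large. Hence $\cH^r\ne0$.
\end{proof}

For a generically large cover, only one value of $r$ can occur.

\begin{coro}\label{cormin}
Under the hypotheses of Theorem \ref{thmin}, assume moreover that $\tX$ is generically large. Then $\cH^n\ne0$ and $\cH^p=0$ for $p<n$. In particular, $\chi(X,K_X)>0$ and $X$ is of general type.
\end{coro}

\begin{proof}
The coherent sheaf generated by $\cH^r$ is $\Gamma$-invariant, hence comes from a subsheaf of rank 1 of $\Omega_X^r$. Its saturation $L$ is a line bundle.

The elements of $\cH^r$ are still $L^2$ when viewed as sections of the pull-back of $L$. Indeed, on a coordinate ball, the sections of $L$ form a closed subspace of the Fr\'echet space of holomorphic $r$-forms. By the open mapping theorem, their size on a smaller ball is bounded by their $L^2$ norm as forms.

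By \ref{poinc}, the line bundle $L$ is big. On the other hand, a line bundle contained in $\Omega_X^r$ has Iitaka dimension at most $r$ (\cite{bo}). Hence $r=n$ and $L=K_X$, and we conclude with \ref{atiyah}.
\end{proof}

\section{Case when the cover is hyperconvex}\label{hyp}

We now apply Theorem \ref{thmin} to the translates of a single function.

\begin{theo}\label{thhyp}
Let $X$ be a smooth projective variety with a Galois cover $\tX$ which is generically large and hyperconvex in measure. Then $\tX$ carries non-zero $L^2$ holomorphic forms in top degree and in no other degree, $X$ is of general type, and $\chi(X,K_X)>0$.
\end{theo}

\begin{proof}
Let $u<0$ be a psh function whose sublevel sets have finite volume. Replacing it with $\max(u,-1)$, we may assume that it is bounded. Let $K$ be a compact set whose translates cover $\tX$, and choose $c<0$ such that $u\le2c$ on $K$. We have
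$$\sum_{\gamma\in\Gamma}\vol\{x\in K\mid u(\gamma x)<c\}<\infty.$$
By the Borel--Cantelli lemma, there exist a point $x_0$ and a finite subset $S$ of $\Gamma$ such that $u(\gamma x_0)\ge c$ for all $\gamma\notin S$.

Let $G$ be a relatively compact open set which contains $x_0$ and all the $\gamma^{-1}K$, for $\gamma\in S$. Its boundary is covered by sets $\gamma_1^{-1}K,\dots,\gamma_N^{-1}K$, with $\gamma_i\notin S$. The function $\min_i(u\circ\gamma_i)$ is then $\le2c$ on $\partial G$ and $\ge c$ at $x_0$, and Corollary \ref{cormin} applies.
\end{proof}

When the sublevel sets are relatively compact, the hypothesis is inherited by subvarieties.

\begin{coro}\label{sub}
Assume that $\tX$ is large and carries a psh function $u<0$ such that $\{u<c\}$ is relatively compact for all $c<0$. Any desingularization $Z$ of a subvariety of $X$ is of general type and satisfies $\chi(Z,K_Z)>0$. Moreover, $K_X$ is ample.
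\end{coro}

\begin{proof}
A component of $Z\times_X\tX$ is a generically large Galois cover of $Z$ and maps properly to $\tX$. Apply Theorem \ref{thhyp} to the pull-back of $\max(u,-1)$. Finally, $X$ is of general type and contains no rational curves, hence $K_X$ is ample (\cite{ka}).
\end{proof}

\section{Growth of the Galois group}\label{gro}

The hypothesis of Theorem \ref{thhyp} can often be read off from $\Gamma$ alone.

\begin{theo}\label{main}
Let $X$ be a smooth projective variety of dimension $n$ and let $\tX\to X$ be a Galois cover with infinite group $\Gamma$. Assume that there is a finite subset $S$ of $\Gamma$ such that all sufficiently large finite sets $\Sigma$ with $S\subset\Sigma\subset\Gamma$ satisfy
\begin{equation}\label{G}
e(\Sigma)\ge\bigl(\log\Card(\Sigma)\bigr)^{n+2}.
\end{equation}
Then $\tX$ is hyperconvex in measure. If it is moreover generically large, we have $\chi(X,K_X)>0$.
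\end{theo}

We start by concentrating Monge--Amp\`ere mass on the ball ${\bf B}$. The principle goes back to Demailly (\cite{de2}), and the infinite volume of a cover was exploited in a related way by Takayama (\cite{ta}).

\begin{lemm}\label{env}
There is a constant $C$ such that, for each $\delta\in(0,1]$, there exists $f_\delta\in\cP_\delta$ with
$$f_\delta\le1,\qquad f_\delta=1\ \hbox{ on }{\bf B},\qquad\vol\{f_\delta>0\}\le C\delta^{-n}.$$
\end{lemm}

\begin{proof}
Let $u$ be the regularized upper envelope of all $\delta\omega$-psh functions which are $\le0$ on $\tX$ and $\le-1$ on ${\bf B}$. Choose a smooth function $\theta:\R\to[0,1]$ with compact support which equals 1 on $[0,1]$. By \ref{rho}, the function $-\theta(\varrho/R)$ is one of the competitors for $R$ large. Hence $-1\le u\le0$, and $u$ equals $-1$ on ${\bf B}$ and has compact support.

Consider the measure $\nu=(\delta\omega+dd^cu)^n$. It vanishes on the open set $\{u<0\}\smallsetminus\overline{\bf B}$, by the usual balayage argument. On $\{u=0\}$, it is at most
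$$(\delta\omega+dd^c\max(u,0))^n=\delta^n\omega^n,$$
by the standard inequality for the Monge--Amp\`ere measure of a maximum. Finally, by Stokes' formula, $\nu$ and $\delta^n\omega^n$ have the same mass on a relatively compact neighborhood of the support of $u$. It follows that
$$\delta^n\int_{\{u<0\}}\omega^n\le\nu(\overline{\bf B}),$$
and the right-hand side is bounded independently of $\delta$ by \ref{cln}. We take $f_\delta=-u$.
\end{proof}

For $\gamma\in\Gamma$, define the Harnack constant
$$h(\gamma)=\inf\Bigl\{\frac{m(f\circ\gamma)}{m(f)}\ \Big|\ f\in\cP_0,\ f\ne0\Bigr\}.$$
It lies in $(0,1]$ by \ref{comp}.

\begin{prop}\label{harn}
Let $\Sigma$ be a non-empty finite subset of $\Gamma$ and let $t>0$. If $h>t$ on $\Sigma$, we have $e(\Sigma)\le t^{-(n+1)}$.
\end{prop}

\begin{proof}
We claim that there exists $\eps\in(0,1]$ such that
\begin{equation}\label{step}
m(f\circ\gamma)\ge t\,m(f)\qquad\hbox{for all $\gamma\in\Sigma$ and all $f\in\cP_\eps$ with $f\ge1$.}
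\end{equation}
Otherwise, this fails for some fixed $\gamma\in\Sigma$ and for functions $f_j\ge1$ in $\cP_{\eps_j}$, with $\eps_j\to0$. The functions $f_j/m(f_j)$ are still in $\cP_{\eps_j}$. By \ref{comp}, a subsequence converges to some $f\in\cP_0$ with $m(f)=1$ and $m(f\circ\gamma)\le t$, which contradicts $h(\gamma)>t$.

The class of functions in (\ref{step}) is $\Gamma$-invariant, hence $m(f\circ\gamma)\ge t^km(f)$ for all $\gamma\in\Sigma^k$. Set $T=2t^{-k}$ and $\delta=\eps/T$, and apply this to $f=1+Tf_\delta$. We get $m(f\circ\gamma)\ge2$, that is, $m(f_\delta\circ\gamma)\ge1/T$, for all $\gamma\in\Sigma^k$. The balls $\gamma{\bf B}$ being disjoint, Lemma \ref{env} implies
$$\Card(\Sigma^k)\,\frac{\vol({\bf B})}{T}\le\int_\tX f_\delta\le C\Bigl(\frac T\eps\Bigr)^n.$$
Thus $\Card(\Sigma^k)=O(t^{-(n+1)k})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $t$ small, the set $\{h>t\}$ contains $S$. Comparing (\ref{G}) with Proposition \ref{harn} on its finite subsets, we obtain
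\begin{equation}\label{count}
\Card\{h>t\}\le C+\exp\bigl(t^{-(n+1)/(n+2)}\bigr).
\end{equation}
Let $u$ be the regularized upper envelope of all psh functions which are $\le0$ on $\tX$ and $\le-1$ on ${\bf B}$. It equals $-1$ on ${\bf B}$, hence is everywhere negative by the maximum principle.

Let $K\supset{\bf B}$ be a compact set whose translates cover $\tX$, and let $\alpha$ be as in \ref{comp}. For each non-zero $f\in\cP_0$, the function $-f/(\alpha\, m(f))$ is a competitor in the definition of $u$. It follows that
$$m(-u\circ\gamma)\le h(\gamma)/\alpha\qquad\hbox{for all }\gamma\in\Gamma.$$
The second inequality of \ref{comp}, applied to $-u\circ\gamma$, then gives, for all $s>0$,
$$\vol\bigl(\gamma K\cap\{u<-s\}\bigr)\le C\exp\bigl(-\alpha^2s/h(\gamma)\bigr).$$
Grouping together the elements $\gamma$ such that $2^{-k-1}<h(\gamma)\le2^{-k}$, we get
$$\vol\{u<-s\}\le C\sum_{k\ge0}\Card\{h>2^{-k-1}\}\,\exp(-\alpha^2s\,2^k).$$
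This series converges by (\ref{count}), because $\frac{n+1}{n+2}<1$. Hence $\tX$ is hyperconvex in measure, and the last assertion follows from Theorem \ref{thhyp}.
\end{proof}

Condition (\ref{G}) is far weaker than the known estimates on product sets. We will use two of these.
\begin{itemize}
\item If $H$ is a hyperbolic group, there is a constant $a>0$ such that every finite subset $\Sigma$ of $H$ which is not contained in a virtually cyclic subgroup satisfies $\Card(\Sigma^k)\ge(a\Card(\Sigma))^{\lfloor(k+1)/2\rfloor}$ for all $k$ (\cite{ds}).
\item The same holds when $H=H_0/H_0^d$ is a {\em Burnside quotient:} here $H_0$ is a non-cyclic torsion-free hyperbolic group, $d$ is odd and sufficiently large in terms of $H_0$, and $H_0^d$ is generated by all $d$-th powers (\cite{cs}).
\end{itemize}
The groups of the second kind are infinite and have finite exponent, so all their complex linear representations have finite image.

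\begin{coro}\label{burn}
Assume that $\tX$ is generically large and that $\Gamma$ embeds in a product $H_1\times\dots\times H_l$, where each $H_i$ is a Burnside quotient or a hyperbolic group, in such a way that none of its projections is virtually cyclic. Then $\chi(X,K_X)>0$.
\end{coro}

\begin{proof}
Let $S$ be a finite generating set of $\Gamma$ and let $\Sigma\supset S$ be finite. One of the projections $\Sigma_i$ of $\Sigma$ has at least $\Card(\Sigma)^{1/l}$ elements. We then have
$$e(\Sigma)\ge e(\Sigma_i)\ge\bigl(a\Card(\Sigma)^{1/l}\bigr)^{1/2},$$
which implies (\ref{G}) for $\Sigma$ large.
\end{proof}

One cannot replace (\ref{G}) with exponential growth, or even with non-amenability, and assuming that $X$ is of general type does not help.

\begin{exam}\label{exel}
Let $C_1$, $C_2$, and $C_3$ be ramified double covers of elliptic curves, and let $Y$ be a desingularization of the quotient of $C_1\times C_2\times C_3$ by the product of the three involutions. The threefold $Y$ is of general type, has a generically large cover with group $\Z^6$, and satisfies $\chi(Y,K_Y)=0$ (\cite{el}, Example 1.13).

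If $C$ is a curve of genus 2, the variety $X=Y\times C$ is again of general type with $\chi(X,K_X)=0$, and it has a generically large cover with non-amenable group $\Gamma=\Z^6\times\pi_1(C)$. The sets predicted by Theorem \ref{main} are easy to find: if $S$ contains 1 and $\Sigma$ is the union of $S$ and of any finite subset of $\Z^6$, then $e(\Sigma)\le\Card(S)$.
\end{exam}

\section{A conjecture}\label{conj}

In Example \ref{exel}, the large sets with slow growth come from an abelian normal subgroup. Our proof produces such sets, but no subgroup. We expect that a subgroup is always present.

\begin{conj*}
Let $X$ be a smooth projective variety and let $\tX\to X$ be a generically large Galois cover with group $\Gamma$. Then,
\begin{itemize}
\item[{\rm a)}] either $\tX$ is hyperconvex in measure;
\item[{\rm b)}] or $\Gamma$ has an infinite virtually nilpotent subgroup which is commensurable with all its conjugates.
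\end{itemize}
\end{conj*}

\begin{rema}
By Theorem \ref{thhyp}, case a) implies $\chi(X,K_X)>0$, so the conjecture would confine the vanishing of $\chi(X,K_X)$ to case b). It holds for the groups which satisfy (\ref{G}), by Theorem \ref{main}. Hyperconvexity in measure is however not necessary for positivity. If $X$ is a double cover of an abelian variety branched along a smooth ample divisor, we have $\chi(X,K_X)>0$. Yet the induced cover with group $\Z^{2n}$ is finite over ${\bf C}^n$, so its bounded psh functions are constant.
\end{rema}

\begin{thebibliography}{ABR}

\bibitem[ABR]{abr} D. Arapura, P. Bressler, and M. Ramachandran, On the fundamental group of a compact K\"ahler manifold, {\em Duke Math. J.} {\bf 68} (1992).

\bibitem[A]{at} M. F. Atiyah, Elliptic operators, discrete groups and von Neumann algebras, {\em Ast\'erisque} {\bf 32--33} (1976).

\bibitem[BT]{bt} E. Bedford and B. A. Taylor, A new capacity for plurisubharmonic functions, {\em Acta Math.} {\bf 149} (1982).

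\bibitem[BK]{bk} Z. B{\l}ocki and S. Ko{\l}odziej, On regularization of plurisubharmonic functions on manifolds, {\em Proc. Amer. Math. Soc.} {\bf 135} (2007).

\bibitem[B]{bo} F. A. Bogomolov, Holomorphic tensors and vector bundles on projective manifolds, {\em Izv. Akad. Nauk SSSR Ser. Mat.} {\bf 42} (1978).

\bibitem[BD]{bd} S. Boucksom and S. Diverio, A note on Lang's conjecture for quotients of bounded domains, {\em \'Epijournal G\'eom. Alg\'ebrique} {\bf 5} (2021).

\bibitem[CS]{cs} R. Coulon and M. Steenbock, Product set growth in Burnside groups, {\em J. \'Ec. polytech. Math.} {\bf 9} (2022).

\bibitem[DS]{ds} T. Delzant and M. Steenbock, Product set growth in groups and hyperbolic geometry, {\em J. Topol.} {\bf 13} (2020).

\bibitem[D1]{de} J.-P. Demailly, {\em Complex analytic and differential geometry,} online book, 2012.

\bibitem[D2]{de2} J.-P. Demailly, A numerical criterion for very ample line bundles, {\em J. Differential Geom.} {\bf 37} (1993).

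\bibitem[DPS]{dps} J.-P. Demailly, T. Peternell, and M. Schneider, Pseudo-effective line bundles on compact K\"ahler manifolds, {\em Internat. J. Math.} {\bf 12} (2001).

\bibitem[DW]{dw} Y. Deng and B. Wang, $L^2$-vanishing theorem and a conjecture of Koll\'ar, arXiv:2409.11399.

\bibitem[EL]{el} L. Ein and R. Lazarsfeld, Singularities of theta divisors and the birational geometry of irregular varieties, {\em J. Amer. Math. Soc.} {\bf 10} (1997).

\bibitem[GL]{gl} M. Green and R. Lazarsfeld, Deformation theory, generic vanishing theorems, and some conjectures of Enriques, Catanese and Beauville, {\em Invent. Math.} {\bf 90} (1987).

\bibitem[G]{gr} M. Gromov, K\"ahler hyperbolicity and $L_2$-Hodge theory, {\em J. Differential Geom.} {\bf 33} (1991).

\bibitem[GZ]{gz} V. Guedj and A. Zeriahi, {\em Degenerate complex Monge--Amp\`ere equations,} EMS Tracts in Mathematics {\bf 26}, 2017.

\bibitem[HW]{hw} W. Hu and P. Wu, Projective surfaces with infinite fundamental group and trivial profinite completion, arXiv:2611.17847.

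\bibitem[Ka]{ka} Y. Kawamata, On the length of an extremal rational curve, {\em Invent. Math.} {\bf 105} (1991).

\bibitem[Ko]{ko} J. Koll\'ar, {\em Shafarevich maps and automorphic forms,} Princeton University Press, 1995.

\bibitem[O]{oa} OpenAI, The abelianity conjecture for special compact K\"ahler manifolds, preprint, 2026, {\tt github.com/openai/math}.

\bibitem[T]{ta} S. Takayama, Non-vanishing theorems on an algebraic variety with large fundamental group, {\em J. Algebraic Geom.} {\bf 10} (2001).

\end{thebibliography}

\end{document}
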